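\documentclass{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Cat}{\operatorname{Cat}}

\begin{document}
\title[Intersecting families and edge subdivisions]
{Intersecting families of facets in cluster complexes and other edge subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Olarte, Santos, Spreer and Stump conjectured that in a pure flag simplicial complex without boundary, no family of pairwise intersecting facets is larger than the largest vertex star. They proved this in dimension at most three. We prove it in every dimension for all complexes obtained from the boundary of a cross-polytope by edge subdivisions. This settles the conjecture for the cluster complexes of all finite root systems and for the duals of all flag nestohedra. We also obtain the sharp bound on the product of the sizes of two cross-intersecting families.
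\end{abstract}

\maketitle

\section{Introduction and results}
\label{intro}

The problem treated here comes from the paper \cite{OSSS} by J.~Olarte, F.~Santos, J.~Spreer and C.~Stump on Erd\H{o}s--Ko--Rado theorems for facets. Let $\Delta$ be a pure simplicial complex. A family of facets of $\Delta$ is \emph{intersecting} if any two of its members have a common vertex. The facets through a fixed vertex form such a family, and we denote by $\mu(\Delta)$ the largest number of facets through a vertex. The complex is \emph{pure-EKR} if no intersecting family has more than $\mu(\Delta)$ members. It is \emph{without boundary} if every nonmaximal face lies in at least two facets.

\begin{conjecture}\cite[Conjecture 1.2]{OSSS}
\label{conj}
Every pure flag simplicial complex without boundary is pure-EKR.
\end{conjecture}

Two cases are singled out in \cite{OSSS} as separate conjectures. One is that of flag manifolds. The other is that of the cluster complexes $\Delta(\Phi)$ of S.~Fomin and A.~Zelevinsky \cite{FZ}, together with their generalizations $\Delta^m(\Phi)$ \cite{FR,Tz}, where $\Delta^1(\Phi)=\Delta(\Phi)$. Both contain a conjecture of G.~Kalai on triangulations of a convex polygon \cite[Conjecture 1.1]{OSSS}, which is the case of $\Delta(\Phi)$ in type $A$.

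Conjecture \ref{conj} was proved in \cite{OSSS} in dimension at most three, and it was checked there by computer for the irreducible cluster complexes of rank at most six. In arbitrary dimension it holds for joins of discrete sets, by a theorem of F.~Holroyd, C.~Spencer and J.~Talbot \cite{HST}. I.~Leader and T.~S.~Tan \cite{LT} recently verified Kalai's bound for families in which any two triangulations share a diagonal through one fixed vertex. For families in which any two share an ear, they came within a factor $17/16+o(1)$ of it.

We consider the following class of complexes. To \emph{subdivide} an edge $\{a,b\}$ of $\Delta$ is to introduce a new vertex $s$ and to replace every facet $F\supseteq\{a,b\}$ by the two facets $(F\setminus\{a\})\cup\{s\}$ and $(F\setminus\{b\})\cup\{s\}$. Let $\cS$ be the smallest class of complexes which contains every $0$-dimensional complex with at least two vertices and is closed under joins and edge subdivisions. Its members are pure, flag and without boundary. It contains all spheres obtained from the boundary of a cross-polytope by edge subdivisions. These are dual to the simple polytopes known as \emph{$2$-truncated cubes} \cite{BV}. Two families of facets are \emph{cross-intersecting} if each member of the first meets each member of the second.

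\begin{theorem}
\label{main}
If $\Delta\in\cS$ and $\cA,\cB$ are cross-intersecting families of facets of $\Delta$, then
\[ |\cA|\,|\cB|\le\mu(\Delta)^2. \]
In particular, $\Delta$ is pure-EKR.
\end{theorem}

Equality holds when $\cA=\cB$ consists of the facets through a suitable vertex. For a finite root system $\Phi$ let $\Cat(\Phi)$ be its Catalan number, that is, the number of facets of $\Delta(\Phi)$. For a simple root $\alpha$ let $\Phi_\alpha$ be the subsystem generated by the other simple roots.

\begin{corollary}
\label{cluster}
The cluster complex $\Delta(\Phi)$ of every finite root system $\Phi$ is pure-EKR. The largest size of an intersecting family of clusters is $\max_\alpha\Cat(\Phi_\alpha)$.
\end{corollary}

In type $A$ the corollary says that an intersecting family of triangulations of an $n$-gon has at most as many members as there are triangulations of an $(n-1)$-gon, as Kalai predicted. In types $E_7$ and $E_8$ the largest sizes are $833$ and $4160$.

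\begin{corollary}
\label{nested}
The simplicial complex dual to any flag nestohedron is pure-EKR. In particular this holds for the complex of tubings of any connected graph.
\end{corollary}

The induction in our proof resembles E.~Tzanaki's proof that the complexes $\Delta^m(\Phi)$ of types $A$ and $B$ are vertex decomposable \cite[Section 4]{Tz}. She removes the diagonals at a vertex of the polygon one at a time and recognizes each link that arises as a join of smaller complexes of the same kind. The statement to be proved is strengthened until it passes to all these links. We too strengthen the statement, with an inequality in place of vertex decomposability. Our stronger statement is the existence of a certain weighting of the sets of vertices, which we call a \emph{frame}. In Section \ref{families} we show that every pure flag complex with a frame satisfies the bound of Theorem \ref{main}. In Section \ref{subdivisions} we construct frames one vertex at a time. For polygons, these vertices are the diagonals which are removed in \cite{Tz}; see Example \ref{polygon}.

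We do not prove Conjecture \ref{conj} in full, and our results do not cover the complexes $\Delta^m(\Phi)$ with $m\ge2$. By Theorem \ref{frame bound}, any further case would follow from the construction of a frame.

\vspace{0.1in}
\emph{Sources of other ideas}. Bounding intersecting families by Parseval's identity is a standard method; see for instance \cite{Fr}. We recall the device of separating the span of a family from its antipodal image by a $\pm1$-valued function from the spectral arguments recently announced for Chv\'atal's conjecture, but we use no result of that work. The von Neumann algebras of right-angled Coxeter groups were applied to flag spheres in \cite{DO}, and to edge subdivisions in \cite{AOS}. The proof of Lemma \ref{amalgam} adapts a classical trick for groups acting on trees, used for example in \cite{Li}, and closely related statements appear in \cite{BBL}. The recursion in Proposition \ref{subdivide} is modelled on Gal's formula for the $\gamma$-polynomial of an edge subdivision \cite{Ga}.

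\section{Preliminaries}
\label{pre}

This section fixes notation, recalls the standard facts that we use, and proves one lemma on projections.

\vspace{0.1in}
\noindent
{\bf Flag complexes.}
All complexes are finite. A complex is \emph{flag} if every set of pairwise adjacent vertices is a face. Throughout, $\Delta$ is a pure flag complex with vertex set $V$ whose facets have $d$ elements, and $\varphi(\Delta)$ is its number of facets. We allow $\Delta=\{\emptyset\}$, for which $d=0$ and $\varphi(\Delta)=1$. The link of a face $F$ is denoted by $\Delta/F$ and its vertex set by $N(F)$. Since $\Delta$ is flag, $N(F)$ is the set of vertices adjacent to every vertex of $F$, and $\Delta/F$ is the induced subcomplex on $N(F)$. We put $N[v]=N(v)\cup\{v\}$. Note that $\mu(\Delta)=\max_v\varphi(\Delta/v)$.

We often write unions by juxtaposition, so that $Tab$ stands for $T\cup\{a,b\}$. Subdividing the edge $ab$ produces a pure flag complex of the same dimension. Its graph is obtained by erasing the edge $ab$ and joining the new vertex to $a$, to $b$ and to the vertices of $N(ab)$.

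Two sets $X,Y\subseteq V$ are \emph{separated} if no vertex of $X\setminus Y$ is adjacent to a vertex of $Y\setminus X$. A function $r:2^V\to\RR$ is \emph{admissible} for $\Delta$ if
\begin{equation}
\label{admissible}
r(X)+r(Y)\le r(X\cup Y)+r(X\cap Y)
\end{equation}
for all separated $X,Y$. Constant functions are admissible. The restriction of an admissible function to an induced subcomplex is admissible for that subcomplex.

\vspace{0.1in}
\noindent
{\bf Right-angled Coxeter groups.}
Let $G$ be the group with generators $g_v$ for $v\in V$, subject to the relations $g_v^2=1$, and $g_ug_v=g_vg_u$ whenever $u$ and $v$ are adjacent. For $S\subseteq V$ let $G_S$ be the subgroup generated by the $g_v$ with $v\in S$. It has the corresponding presentation. Every $g\ne1$ has a nonempty \emph{support} in $V$, and $g\in G_S$ if and only if $S$ contains this support \cite{Da}. If $X$ and $Y$ are separated, the presentations show that $G_{X\cup Y}$ is the free product of $G_X$ and $G_Y$ amalgamated over $G_{X\cap Y}$.

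\vspace{0.1in}
\noindent
{\bf Group von Neumann algebras.}
The group $G$ acts by left translation on the Hilbert space $\ell^2(G)$, with basis $(\delta_g)_{g\in G}$. Let $\cM$ be the von Neumann algebra generated by $G$, and let $\cM_S$ be the one generated by $G_S$. For $x\in\cM$ write $x\delta_1=\sum_g\widehat x(g)\delta_g$ and $\tau(x)=\widehat x(1)$. We use the following textbook facts \cite{BO,KR}.
\begin{itemize}
\item[(a)] An element $x\in\cM$ is determined by $x\delta_1$. The functional $\tau$ is a faithful trace, with $\tau(1)=1$ and $\tau(x^*x)=\sum_g|\widehat x(g)|^2$.
\item[(b)] If $x\in\cM_S$ then $\widehat x$ vanishes outside $G_S$. Restriction of the coefficients $\widehat x(g)$ to $g\in G_S$ defines a positive linear map $E_S:\cM\to\cM_S$. It preserves $\tau$ and satisfies $E_S(yxz)=yE_S(x)z$ for $y,z\in\cM_S$.
\item[(c)] The projections of $\cM_S$ are closed under arbitrary joins $\vee$ and meets $\wedge$, and they include the range projection of every element of $\cM_S$. For projections $p,q\in\cM$ we have $\tau(p)+\tau(q)=\tau(p\vee q)+\tau(p\wedge q)$.
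\end{itemize}
Let $\chi:G\to\{\pm1\}$ be the homomorphism sending every $g_v$ to $-1$. Conjugation by the unitary operator $\delta_g\mapsto\chi(g)\delta_g$ is an automorphism $\theta$ of $\cM$ with $\theta(g_v)=-g_v$. It preserves $\tau$ and every $\cM_S$.

\begin{lemma}
\label{amalgam}
Let $X,Y\subseteq V$ be separated, and let $p\in\cM_X$ and $q\in\cM_Y$ be projections. Then there is a projection $z\in\cM_{X\cap Y}$ with $p\wedge q\le z\le p\vee q$.
\end{lemma}

\begin{proof}
Put $H=G_{X\cap Y}$. By the normal form theorem for amalgams \cite{Se}, every element of $G_{X\cup Y}\setminus H$ is a product of factors taken alternately from $G_X\setminus H$ and $G_Y\setminus H$. The element determines from which of these two sets the last factor comes. Let $B$ be the set of elements whose last factor comes from $G_X\setminus H$.

Left multiplication by $G_Y$ does not change the type of the last factor of an element outside $G_Y$, and the same holds for $G_X$. Since $B\cap G_Y=\emptyset$ and $B\cup H=G_X\cup(B\setminus G_X)$, we get
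\[ G_YB=B,\qquad G_X(B\cup H)=B\cup H. \]
Let $\Pi_B$ and $\Pi_H$ be the orthogonal projections of $\ell^2(G)$ onto $\ell^2(B)$ and $\ell^2(H)$. Then $\Pi_B$ commutes with $q$, and $\Pi_B+\Pi_H$ commutes with $p$.

Let $e=p\wedge q$ and $e'=1-p\vee q$. From $e=qe$ and $e'q=0$ we obtain $e'\Pi_Be=e'q\Pi_Be=0$. In the same way, using $p$, we obtain $e'(\Pi_B+\Pi_H)e=0$. Hence $e'\Pi_He=0$. Write $E=E_{X\cap Y}$. As $\Pi_He\delta_1=E(e)\delta_1$, it follows from (a) that $e'E(e)=0$.

Let $z\in\cM_{X\cap Y}$ be the range projection of $E(e)$. Then $e'z=0$, so $z\le p\vee q$. Moreover
\[ \tau\big((1-z)e(1-z)\big)=\tau\big((1-z)E(e)(1-z)\big)=0. \]
Since $\tau$ is faithful, this gives $e\le z$.
\end{proof}

\section{Frames and intersecting families}
\label{families}

A \emph{weighting} of $\Delta$ is a function $\omega:2^V\to\RR_{\ge0}$. For $r:2^V\to\RR$ we write $\langle\omega,r\rangle=\sum_{S\subseteq V}\omega(S)r(S)$. For a face $F$ we define a weighting $\omega_F$ of $\Delta/F$ by
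\[ \omega_F(T)=2^{-|F|}\sum_{S\supseteq F,\ S\cap N(F)=T}\omega(S). \]
Then $(\omega_F)_v=\omega_{Fv}$ for $v\in N(F)$. Finally, we define $D_\Delta r:2^V\to\RR$ by
\[ D_\Delta r(S)=\sum_{v\in S}\Big(2r(S\cap N[v])-r(S\cap N(v))\Big). \]

\begin{definition}
\label{def frame}
For $d=0$, a weighting $\omega$ is a frame if $\omega(\emptyset)=1$. For $d\ge1$, it is a frame if
\begin{itemize}
\item[{\rm(i)}] $\omega_v$ is a frame of $\Delta/v$ for every vertex $v$, and
\item[{\rm(ii)}] $\langle\omega,D_\Delta r\rangle\le2d\,\langle\omega,r\rangle$ for every function $r$ which is admissible for $\Delta$.
\end{itemize}
\end{definition}

If $\omega$ is a frame, then $\omega_F$ is a frame of $\Delta/F$ for every face $F$. The aim of this section is the following theorem.

\begin{theorem}
\label{frame bound}
Let $\Delta$ be a pure flag complex with $d\ge1$ which has a frame. Then $|\cA|\,|\cB|\le\mu(\Delta)^2$ for all cross-intersecting families $\cA,\cB$ of facets.
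\end{theorem}

\begin{lemma}
\label{mass}
If $\omega$ is a frame, then $\sum_S\omega(S)=\varphi(\Delta)$, and $\sum_{S\ni v}\omega(S)=2\varphi(\Delta/v)$ for every vertex $v$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. The second formula is the first one for the frame $\omega_v$. Condition (ii) for the constant functions $1$ and $-1$ gives
\[ 2d\sum_S\omega(S)=\sum_S|S|\,\omega(S)=2\sum_v\varphi(\Delta/v)=2d\,\varphi(\Delta).\qedhere \]
\end{proof}

We now attach admissible functions to an arbitrary family $\cA$ of facets. For a vertex $v$ let $P_v=(1+g_v)/2$, and for a face $F$ let $P_F=\prod_{v\in F}P_v$. The factors commute, so $P_F$ is a projection. Put
\[ U_\cA=\bigvee_{F\in\cA}P_F. \]
Let $F$ be any face and let $S\subseteq N(F)$. Then $P_F$ commutes with $\cM_S$. The projections $q\in\cM_S$ with $qP_F\le U_\cA$ are therefore closed under joins, and there is a largest one. We denote it by $q_F(S)$ and set
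\[ r_F(S)=\tau(q_F(S)). \]

\begin{lemma}
\label{functions}
The functions $r_F$ are nonnegative and have the following properties.
\begin{itemize}
\item[{\rm(i)}] If $F\in\cA$, then $r_F(\emptyset)=1$.
\item[{\rm(ii)}] $r_F$ is admissible for $\Delta/F$.
\item[{\rm(iii)}] If $v\in N(F)$ and $T\subseteq N(Fv)$, then $r_{Fv}(T)\le2r_F(Tv)-r_F(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
Nonnegativity is clear, and (i) holds because $P_F\le U_\cA$ for $F\in\cA$.

For (ii), let $X,Y\subseteq N(F)$ be separated and put $p=q_F(X)$ and $q=q_F(Y)$. We have $(p\vee q)P_F\le U_\cA$, so $p\vee q\le q_F(X\cup Y)$. The projection $z$ of Lemma \ref{amalgam} also satisfies $zP_F\le U_\cA$, so $p\wedge q\le z\le q_F(X\cap Y)$. Taking traces and using (c) gives (\ref{admissible}).

For (iii), note that $P_v$ commutes with $\cM_T$. Hence
\[ p=q_{Fv}(T)P_v+q_F(T)(1-P_v) \]
is a projection in $\cM_{Tv}$, and $pP_F\le U_\cA$. Thus $\tau(p)\le r_F(Tv)$. Since $v\notin T$, we have $\tau(xg_v)=0$ for all $x\in\cM_T$. It follows that $2\tau(p)=r_{Fv}(T)+r_F(T)$.
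\end{proof}

\begin{proposition}
\label{count}
If $\omega$ is a frame of $\Delta$, then $|\cA|\le\langle\omega,r_\emptyset\rangle$ for every family $\cA$ of facets.
\end{proposition}

\begin{proof}
We prove the same for all links. Let $n(F)$ be the number of members of $\cA$ which contain the face $F$. We show that $n(F)\le\langle\omega_F,r_F\rangle$ by induction on $k=d-|F|$.

If $k=0$, then $\omega_F(\emptyset)=1$ and the claim follows from Lemma \ref{functions}(i). Let $k\ge1$. Every facet containing $F$ has exactly $k$ vertices in $N(F)$, so
\begin{align*}
k\,n(F)=\sum_{v\in N(F)}n(Fv)
&\le\sum_{v\in N(F)}\langle\omega_{Fv},r_{Fv}\rangle\\
&=\frac12\sum_{S\subseteq N(F)}\omega_F(S)\sum_{v\in S}r_{Fv}(S\cap N(v))\\
&\le\frac12\langle\omega_F,D_{\Delta/F}\,r_F\rangle\\
&\le k\,\langle\omega_F,r_F\rangle.
\end{align*}
The first inequality is the induction hypothesis and the second is Lemma \ref{functions}(iii). The third is condition (ii) for the frame $\omega_F$, which applies by Lemma \ref{functions}(ii).
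\end{proof}

\noindent
{\em Proof of Theorem \ref{frame bound}.}
We may assume that $\cA$ and $\cB$ are nonempty. Let $F\in\cA$ and $F'\in\cB$, and let $v$ be a common vertex. Then $P_F\le P_v$ and $\theta(P_{F'})\le1-P_v$. Hence the projections $U_\cA$ and $\theta(U_\cB)$ are orthogonal. Put
\[ h=2U_\cA-1,\qquad t=\tau(h). \]
Since $h$ is self-adjoint and $h^2=1$, we have $\sum_{g\ne1}|\widehat h(g)|^2=1-t^2$.

Fix $S\subseteq V$. Let $p$ and $p'$ be the projections $q_\emptyset(S)$ attached to $\cA$ and to $\cB$, with traces $r^\cA(S)$ and $r^\cB(S)$, and let $q=\theta(p')$. Then $p$ and $q$ lie in $\cM_S$, and they satisfy $p\le U_\cA$ and $q\le1-U_\cA$. Therefore $hp=p$ and $hq=-q$. By (b), the self-adjoint element $x=E_S(h)-t$ satisfies
\[ xp=(1-t)p,\qquad xq=-(1+t)q. \]
As $p$ and $q$ are orthogonal, $\tau(x^2)\ge\tau(x^2p)+\tau(x^2q)$. This means that
\begin{equation}
\label{local}
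(1-t)^2r^\cA(S)+(1+t)^2r^\cB(S)\le\sum_{g\in G_S,\ g\ne1}|\widehat h(g)|^2.
\end{equation}

Let $\omega$ be a frame. Multiply (\ref{local}) by $\omega(S)$ and sum over $S$. An element $g\ne1$ has some vertex $v$ in its support, and it lies in $G_S$ only if $v\in S$. By Lemma \ref{mass}, the term $|\widehat h(g)|^2$ thus receives total weight at most $2\varphi(\Delta/v)\le2\mu(\Delta)$. Applying Proposition \ref{count} to the left side, we obtain
\[ (1-t)^2|\cA|+(1+t)^2|\cB|\le2(1-t^2)\,\mu(\Delta). \]
The left side is positive, so $1-t^2>0$. By the inequality of the arithmetic and geometric means, the left side is at least $2(1-t^2)\sqrt{|\cA|\,|\cB|}$. The theorem follows. \qed

\section{Edge subdivisions}
\label{subdivisions}

We complete the proof of Theorem \ref{main} by showing that every complex in $\cS$ has a frame.

\begin{lemma}
\label{points}
Let $\Delta$ consist of $k\ge2$ isolated vertices. The weighting with $\omega(V)=2$, $\omega(\emptyset)=k-2$ and all other values zero is a frame.
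\end{lemma}

\begin{proof}
We have $\omega_v(\emptyset)=1$ for every $v$, which is condition (i). Condition (ii) simplifies to
\[ \sum_{v\in V}r(\{v\})\le r(V)+(k-1)r(\emptyset). \]
Any two sets of vertices are separated, so this follows from $k-1$ applications of (\ref{admissible}).
\end{proof}

\begin{lemma}
\label{join}
If $\omega^1$ and $\omega^2$ are frames of $\Delta_1$ and $\Delta_2$, then $\omega(S_1\cup S_2)=\omega^1(S_1)\,\omega^2(S_2)$ defines a frame of the join $\Delta=\Delta_1*\Delta_2$.
\end{lemma}

\begin{proof}
Let the facets of $\Delta_i$ have $d_i$ elements. We use induction on $d_1+d_2$, the statement being trivial if $d_1$ or $d_2$ is zero. For a vertex $v$ of $\Delta_1$, the weighting $\omega_v$ is the product of $\omega^1_v$ and $\omega^2$, and similarly for $\Delta_2$. This gives (i).

Let $r$ be admissible for $\Delta$. For fixed $S_2$ the function $r(\,\cdot\cup S_2)$ is admissible for $\Delta_1$, and for fixed $S_1$ the function $r(S_1\cup\cdot\,)$ is admissible for $\Delta_2$. Moreover
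\[ D_\Delta r(S_1\cup S_2)=D_{\Delta_1}[r(\,\cdot\cup S_2)](S_1)+D_{\Delta_2}[r(S_1\cup\cdot\,)](S_2). \]
Summing against $\omega$ gives $\langle\omega,D_\Delta r\rangle\le(2d_1+2d_2)\langle\omega,r\rangle$.
\end{proof}

Now let $\Delta'$ be obtained from $\Delta$ by subdividing the edge $ab$, with new vertex $s$, and put $L=N(ab)$. The symbol $N$ continues to refer to $\Delta$. For $S\subseteq V$ define
\[ S^+=\begin{cases}S\cup\{s\}&\text{if }a,b\in S,\\ S&\text{otherwise.}\end{cases} \]

\begin{lemma}
\label{pullback}
Let $r$ be admissible for $\Delta'$ and put $r^+(S)=r(S^+)$ for $S\subseteq V$. Then $r^+$ is admissible for $\Delta$, and
\[ D_{\Delta'}r(S^+)\le D_\Delta r^+(S)+\begin{cases}r(S\cap L)&\text{if }a,b\in S,\\ 0&\text{otherwise.}\end{cases} \]
\end{lemma}

\begin{proof}
Let $X,Y$ be separated in $\Delta$. Clearly $(X\cap Y)^+=X^+\cap Y^+$. If $a,b\in X\cup Y$, then both lie in $X$ or both lie in $Y$, because they are adjacent in $\Delta$. Thus $(X\cup Y)^+=X^+\cup Y^+$.

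Next, $X^+$ and $Y^+$ are separated in $\Delta'$. Indeed, only the edges at $s$ are new. Suppose that $s\in X^+\setminus Y^+$. Then $a,b\in X$, and one of them lies in $X\setminus Y$. Hence $Y\setminus X$ contains no vertex of $Lab$, that is, no neighbour of $s$. The case $s\in Y^+\setminus X^+$ is symmetric. This proves that $r^+$ is admissible.

If $S$ does not contain both $a$ and $b$, then $S^+=S$ induces the same graph in $\Delta$ and in $\Delta'$, and $r^+=r$ on its subsets. The inequality is then an equality.

Assume that $a,b\in S$. A vertex $v\in S\setminus\{a,b\}$ is adjacent to $s$ exactly when it is adjacent to both $a$ and $b$. It therefore contributes the same term to $D_{\Delta'}r(S^+)$ and to $D_\Delta r^+(S)$. To compare the other terms, put
\[ T=S\cap L,\qquad A=(S\cap N(a))\setminus\{b\},\qquad B=(S\cap N(b))\setminus\{a\}. \]
The vertices $a$, $b$ and $s$ contribute to $D_{\Delta'}r(S^+)$ the sum
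\[ \Sigma'=[2r(Aas)-r(As)]+[2r(Bbs)-r(Bs)]+[2r(Tabs)-r(Tab)], \]
while $a$ and $b$ contribute to $D_\Delta r^+(S)$ the sum
\[ \Sigma=[2r(Aabs)-r(Ab)]+[2r(Babs)-r(Ba)]. \]
We must show that $\Sigma'\le\Sigma+r(T)$.

In $\Delta'$ the vertices $a$ and $b$ are not adjacent. Moreover $T\subseteq A$, and no vertex of $A\setminus T$ is adjacent to $b$ or to $s$. Hence (\ref{admissible}) gives
\begin{align*}
r(Aas)+r(Abs)&\le r(Aabs)+r(As),\\
r(Aas)+r(Tabs)&\le r(Aabs)+r(Tas),\\
r(Ab)+r(Tbs)&\le r(Abs)+r(Tb).
\end{align*}
The sum of these three inequalities is
\[ [2r(Aas)-r(As)]+r(Tabs)+r(Tbs)-r(Tas)-r(Tb)\le2r(Aabs)-r(Ab). \]
Exchanging the roles of $a$ and $b$, we also have
\[ [2r(Bbs)-r(Bs)]+r(Tabs)+r(Tas)-r(Tbs)-r(Ta)\le2r(Babs)-r(Ba). \]
Adding the last two inequalities yields
\[ \Sigma'+r(Tab)-r(Ta)-r(Tb)\le\Sigma. \]
Finally $r(Ta)+r(Tb)\le r(Tab)+r(T)$, once more by (\ref{admissible}), and the lemma follows.
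\end{proof}

\begin{proposition}
\label{subdivide}
Let $\omega$ be a frame of $\Delta$. Let $\omega^+$ be the weighting of $\Delta'$ which gives weight $\omega(S)$ to $S^+$ for each $S\subseteq V$, and weight zero to all other sets. Extend $\omega_{ab}$ by zero to the sets not contained in $L$. Then
\[ \omega'=\omega^++\omega_{ab} \]
is a frame of $\Delta'$.
\end{proposition}

\begin{proof}
We proceed by induction on $d\ge2$. To verify condition (i) of Definition \ref{def frame}, let $v$ be a vertex of $\Delta'$. If $v\notin L$, then the summand $\omega_{ab}$ does not contribute to $\omega'_v$. We distinguish four cases.

First, let $v\notin Labs$. Then $v$ is adjacent to at most one of $a$ and $b$, and it is not adjacent to $s$. Hence $\Delta'/v=\Delta/v$ and $\omega'_v=\omega_v$.

Second, let $v=a$; the case $v=b$ is symmetric. Then $\Delta'/a$ is the complex $\Delta/a$ with the vertex $b$ renamed $s$. The same renaming takes $\omega_a$ to $\omega'_a$.

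Third, let $v=s$. Then $\Delta'/s$ is the join of $\Delta/ab$ with the two isolated vertices $a$ and $b$. We have $\omega'_s(Tab)=2\omega_{ab}(T)$ for $T\subseteq L$, and all other values of $\omega'_s$ vanish. This is a frame by Lemmas \ref{points} and \ref{join}.

Fourth, let $v\in L$, so that $d\ge3$. Then $\Delta'/v$ is obtained from $\Delta/v$ by subdividing $ab$, and $\omega'_v=(\omega_v)^++(\omega_v)_{ab}$. This is a frame by the induction hypothesis.

To verify condition (ii), let $r$ be admissible for $\Delta'$. By Lemma \ref{pullback} and condition (ii) for $\omega$,
\begin{align*}
\langle\omega^+,D_{\Delta'}r\rangle
&\le\langle\omega,D_\Delta r^+\rangle+\sum_{S\supseteq\{a,b\}}\omega(S)\,r(S\cap L)\\
&\le2d\,\langle\omega^+,r\rangle+4\,\langle\omega_{ab},r\rangle.
\end{align*}
The subcomplex of $\Delta'$ induced on $L$ is $\Delta/ab$, and $\omega_{ab}$ is a frame of it. Therefore
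\[ \langle\omega_{ab},D_{\Delta'}r\rangle\le2(d-2)\,\langle\omega_{ab},r\rangle, \]
where both sides vanish if $d=2$. The sum of the two estimates is $\langle\omega',D_{\Delta'}r\rangle\le2d\,\langle\omega',r\rangle$, as required.
\end{proof}

\noindent
{\em Proof of Theorem \ref{main}.}
Every complex in $\cS$ has a frame, by Lemmas \ref{points} and \ref{join} and Proposition \ref{subdivide}. The inequality now follows from Theorem \ref{frame bound}. For an intersecting family $\cA$, take $\cB=\cA$. \qed

\begin{example}
\label{polygon}
{\rm
Let $\Delta$ be the complex of noncrossing diagonals of a convex polygon with vertices $x,y,1,2,\ldots,n$ in cyclic order, where $n\ge2$. We check directly that $\Delta\in\cS$, by treating the diagonals at $y$ one at a time as in \cite[Proposition 4.1]{Tz}. For $n=2$ the complex consists of two points, so let $n\ge3$. Put
\[ v=\{x,1\},\qquad w_j=\{y,j\}\ \ (2\le j\le n),\qquad b_j=\{x,j\}\ \ (2\le j\le n-1). \]
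For $1\le k\le n-1$, let $\Delta_k$ be the flag complex whose graph is obtained from that of $\Delta$ by deleting $w_{k+1},\ldots,w_{n-1}$ and joining $w_n$ to $b_{k+1},\ldots,b_{n-1}$. Then $\Delta_{n-1}=\Delta$. The complex $\Delta_1$ is the join of the two isolated vertices $v$ and $w_n$ with $\Delta/v$, the complex of a smaller polygon.

For $k\ge2$, the common neighbours of $w_n$ and $b_k$ in $\Delta_{k-1}$ are the $w_j$ with $j<k$, the $b_j$ with $j>k$, and the diagonals with both ends in $\{1,\ldots,n\}$ which do not cross $b_k$. Together with $w_n$ and $b_k$, these are exactly the neighbours of $w_k$ in $\Delta_k$. Hence $\Delta_k$ arises from $\Delta_{k-1}$ by subdividing the edge $\{w_n,b_k\}$, with new vertex $w_k$. By induction on $n$ we get $\Delta\in\cS$.

A diagonal lies in $C_iC_{n-i}$ triangulations for some $1\le i\le n-1$, where $C_i$ is the $i$-th Catalan number. The Catalan numbers are log-convex, so $\mu(\Delta)=C_{n-1}$. This is the number of triangulations of a polygon with one vertex fewer.
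}
\end{example}

\noindent
{\em Proof of Corollary \ref{cluster}.}
M.~Gorsky \cite{Go} proved that the generalized associahedron of every finite type is combinatorially a $2$-truncated cube. Equivalently, $\Delta(\Phi)$ is obtained from the boundary of a cross-polytope by a sequence of edge subdivisions. Thus $\Delta(\Phi)\in\cS$ and Theorem \ref{main} applies. By \cite[Section 3]{FZ}, every vertex of $\Delta(\Phi)$ is carried by an automorphism to a negative simple root $-\alpha$, and the link of $-\alpha$ is $\Delta(\Phi_\alpha)$. Hence $\mu(\Delta(\Phi))=\max_\alpha\Cat(\Phi_\alpha)$. \qed

\vspace{0.1in}
\noindent
{\em Proof of Corollary \ref{nested}.}
V.~Volodin \cite{Vo,BV} proved that every flag nestohedron is combinatorially a $2$-truncated cube. Its dual complex therefore lies in $\cS$. The complex of tubings of a connected graph is dual to its graph associahedron, which is a flag nestohedron. \qed

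\begin{thebibliography}{99}

\bibitem{AOS} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Edge subdivisions, the $L^2$-homology of right-angled Coxeter groups, and the Singer conjecture}, preprint, 2024.

\bibitem{BBL} S.~T.~Belinschi, H.~Bercovici and W.~Liu, \emph{The atoms of operator-valued free convolutions}, J. Operator Theory {\bf 85} (2021).

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-Algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

\bibitem{BV} V.~M.~Buchstaber and V.~D.~Volodin, \emph{Combinatorial $2$-truncated cubes and applications}, in: Associahedra, Tamari Lattices and Related Structures, Progr. Math. {\bf 299}, Birkh\"auser, 2012, 161--186.

\bibitem{Da} M.~W.~Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem{DO} M.~W.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. {\bf 5} (2001), 7--74.

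\bibitem{FR} S.~Fomin and N.~Reading, \emph{Generalized cluster complexes and Coxeter combinatorics}, Int. Math. Res. Not. (2005), 2709--2757.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \emph{$Y$-systems and generalized associahedra}, Ann. of Math. {\bf 158} (2003), 977--1018.

\bibitem{Fr} E.~Friedgut, \emph{On the measure of intersecting families, uniqueness and stability}, Combinatorica {\bf 28} (2008), 503--528.

\bibitem{Ga} \'S.~R.~Gal, \emph{Real root conjecture fails for five- and higher-dimensional spheres}, Discrete Comput. Geom. {\bf 34} (2005), 269--284.

\bibitem{Go} M.~A.~Gorsky, \emph{Subword complexes and $2$-truncated cubes}, Russian Math. Surveys {\bf 69} (2014), 572--574.

\bibitem{HST} F.~Holroyd, C.~Spencer and J.~Talbot, \emph{Compression and Erd\H{o}s--Ko--Rado graphs}, Discrete Math. {\bf 293} (2005), 155--164.

\bibitem{KR} R.~V.~Kadison and J.~R.~Ringrose, \emph{Fundamentals of the Theory of Operator Algebras}, Vols.~I and II, Academic Press, 1983 and 1986.

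\bibitem{LT} I.~Leader and T.~S.~Tan, \emph{Some results on intersecting families of triangulations}, arXiv:2610.39116.

\bibitem{Li} P.~A.~Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. {\bf 5} (1993), 561--576.

\bibitem{OSSS} J.~Olarte, F.~Santos, J.~Spreer and C.~Stump, \emph{The EKR property for flag pure simplicial complexes without boundary}, J. Combin. Theory Ser. A {\bf 172} (2020); arXiv:1710.02518.

\bibitem{Se} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{Tz} E.~Tzanaki, \emph{Polygon dissections and some generalizations of cluster complexes}, J. Combin. Theory Ser. A {\bf 113} (2006), 1189--1198.

\bibitem{Vo} V.~D.~Volodin, \emph{Cubical realizations of flag nestohedra and proof of Gal's conjecture for them}, Russian Math. Surveys {\bf 65} (2010), 188--190.

\end{thebibliography}

\end{document}
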